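\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newcommand{\wF}{\widetilde F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Specification and Chebotarev for Reeb flows]{Specification and a Chebotarev theorem for Reeb flows on hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E30, 37C27, 53E50, 57K32}

\begin{abstract}
We prove that every Reeb flow on a closed hyperbolic three-manifold has the specification property up to homotopy. After removing end pieces which stay near a point or near one of finitely many closed geodesics, any orbit segments can be joined by paths of bounded length into a loop freely homotopic to a closed orbit. No nondegeneracy, convexity or tightness is assumed, and the flow is not perturbed. We deduce a Chebotarev theorem: every conjugacy class of every finite quotient of the fundamental group contains a positive proportion of the homotopy classes of closed orbits. In particular, for a free action of a finite group, every element is the symmetry of exponentially many closed orbits. On every non-hyperbolic closed oriented three-manifold, some Reeb flow violates the Chebotarev theorem.
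\end{abstract}

\maketitle

\section{Introduction}

Since Poincar\'e and Birkhoff, periodic motions with two degrees of freedom have been found by studying the return map of a surface of section. The basic tool for the annulus is the following result \cite{Franks92,Franks96}.

\begin{theorem*}[Franks]
An area preserving homeomorphism of the annulus, isotopic to the identity, has either no periodic points or infinitely many.
\end{theorem*}

Hofer, Wysocki and Zehnder \cite{HWZ} used it to show that a dynamically convex Reeb flow on $S^3$ has two or infinitely many simple closed orbits. After the advances in \cite{CDR,CGHHL}, this dichotomy is now known for all Reeb flows on closed connected three-manifolds \cite{CGE,LL}. We will use the following theorem. A \emph{Birkhoff section} is a compact oriented immersed surface $S$ whose boundary covers a finite union $L$ of closed orbits, whose interior is embedded in $M\setminus L$ and transverse to the flow, and which meets every orbit segment of some fixed length. Passing to a component, we always take $S$ connected.

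\begin{theorem*}[Cristofaro-Gardiner and Edtmair {\cite[Theorem 1]{CGE}}]
Every Reeb flow on a closed connected three-manifold $M$ has a Birkhoff section.
\end{theorem*}

Liu, Wang and Yan \cite{LWY} studied the next question: which symmetries do the infinitely many orbits have? They refined Franks' theorem, and proved that a dynamically convex flow on $S^3$ invariant under the diagonal action of $\mathbb Z_p$ has two or infinitely many invariant closed orbits. In general, if a finite group $G$ acts freely on $M'$ and $M=M'/G$, the symmetry of an orbit is its conjugacy class under $\pi_1(M)\to G$. For Anosov and pseudo-Anosov flows, the distribution of these classes is given by Chebotarev theorems \cite{AS,PP,McM}. They rest on hyperbolicity, which allows orbit segments to be glued into closed orbits. This is Bowen's specification property \cite{Bowen}.

In this article we show that, when the \emph{manifold} is hyperbolic, versions of both statements hold for \emph{every} Reeb flow. The main results are Theorems \ref{thm:spec} and \ref{thm:cheb}. They follow from a gluing theorem for surface homeomorphisms, which we state first.

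\subsection{Periodic orbits for surface homeomorphisms}
Let $F$ be a connected oriented surface, closed or with finitely many punctures, with $\chi(F)<0$ and universal cover $\wF$. Let $f$ be an orientation preserving homeomorphism of $F$. Let $\Gamma$ be the group of pairs $(g,n)$ where $g$ is a lift of $f^n$ to $\wF$. We write $g$ for the pair and put $\deg g=n$.

Suppose that the Nielsen--Thurston normal form $\varphi$ of $f$ has a pseudo-Anosov component. Let $F_0$ be the union of this component and its images under $\varphi$. We take $F_0$ compact, by removing annuli around the punctures and the reducing curves. Let $E$ be one component of the preimage of $F_0$ in $\wF$, and let $\cN$ be the set of components of the complement of this preimage. The group $\Gamma$ permutes both kinds of components, through the lifts of the powers of $\varphi$. Let $\Gamma_0$ be the stabilizer of $E$.

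\begin{theorem}\label{thm:surface}
There are a semigroup $\cM\subset\Gamma$, a compact set $K\subset F$, and a map $x\mapsto N(x)\in\cN$ defined at the points of $\wF$ not lying over $K$, with the following properties.
\begin{enumerate}
\item[(i)] Every element of $\cM$ has positive degree and a fixed point in $\wF$.
\item[(ii)] The group generated by $\cM$ contains $\Gamma_0$.
\item[(iii)] For every compact $\widetilde K\subset\wF$ lying over $K$ there is a finite set $\Phi\subset\Gamma$ such that, whenever $\deg g\ge0$ and $g\widetilde K\cap\widetilde K\neq\emptyset$, we have $k'gk\in\cM$ for some $k,k'\in\Phi$.
\item[(iv)] If $\deg g=n\geq0$, $x$ lies over $z$, and $z,f(z),\dots,f^n(z)\notin K$, then $N(gx)=gN(x)$. The map $N$ takes finitely many values on each compact set, and is constant on each lift of a small neighborhood of a puncture.
\end{enumerate}
\end{theorem}

\begin{remark}
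Nielsen theory and Handel's global shadowing \cite{Handel} produce the orbits of $f$ which imitate those of $\varphi$. Property (iii) concerns all orbit segments of $f$ with ends in $K$, including those that $\varphi$ does not have. The class of $f$ may be reducible, and the segments may cross the reducing curves. This generality is needed for Reeb flows.
\end{remark}

\subsection{Applications in Reeb dynamics}
Let $\lambda$ be any contact form on a closed hyperbolic three-manifold $M$. Let $S$ be a Birkhoff section, with interior $F$. We measure orbit segments and closed orbits by their number of returns to $F$. For a closed orbit this is its period under the return map. The finitely many boundary orbits are not counted.

\begin{theorem}[Specification]\label{thm:spec}
There are a compact set $K\subset F$, a constant $C$ and finitely many closed geodesics of $M$ with the following properties.
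\begin{enumerate}
\item Let $\sigma_1,\dots,\sigma_r$ be orbit segments with endpoints in $K$, making $n_1,\dots,n_r$ returns. There are paths $c_1,\dots,c_r$ of length at most $C$ such that $\sigma_1c_1\cdots\sigma_rc_r$ is a loop freely homotopic to a closed orbit, possibly multiply covered, with at most $n_1+\dots+n_r+Cr$ returns.
\item Every lift to $\mathbb H^3$ of an orbit segment disjoint from $K$ stays within distance $C$ of a point, or of a lift of one of these geodesics.
\end{enumerate}
\end{theorem}

Let $\cP(n)$ be the set of free homotopy classes in $M$ which contain a simple closed orbit with at most $n$ returns.

\begin{theorem}[Chebotarev]\label{thm:cheb}
The limit $h=\lim\frac1n\log\sharp\cP(n)$ exists and is positive. Let $\rho:\pi_1(M)\to G$ be a homomorphism with dense image in a compact group, and let $\Omega\subset G$ be a nonempty open set invariant under conjugation. Let $\cP_\Omega(n)$ consist of the classes in $\cP(n)$ which $\rho$ sends into $\Omega$. Then there is $c>0$ such that, for all large $n$,
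\[
\sharp\cP_\Omega(n)\ge c\,\sharp\cP(n)\qquad\text{and}\qquad \sharp\cP_\Omega(n)\ge c\,\frac{e^{hn}}{n}.
\]
In particular, this applies to every conjugacy class of every finite quotient of $\pi_1(M)$.
\end{theorem}

The proof also shows that $h$ is the growth rate of the homotopy classes of all orbit segments. For symmetric orbits we obtain the following.

\begin{corollary}\label{cor:sym}
Let a finite group $G$ act freely on a closed hyperbolic three-manifold, preserving a contact form. There is $c>0$ such that, for every $g\in G$ and all large $T$, at least $e^{cT}$ simple closed orbits of period at most $T$ have stabilizer $\langle g\rangle$.
\end{corollary}

Hyperbolicity of $M$ is exactly the right assumption.

\begin{theorem}\label{thm:converse}
A closed connected oriented three-manifold $M$ is hyperbolic if and only if every Reeb flow on $M$ has infinitely many simple closed orbits in every conjugacy class of every finite quotient of $\pi_1(M)$.
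\end{theorem}

\begin{remark}
Reeb flows on these manifolds were known to have positive entropy, by \cite{CDR} in the nondegenerate case and by \cite{CGE} in general; see also \cite{Ent}. Theorem \ref{thm:cheb} gives a positive proportion, with orbits ordered by returns. We do not claim an exact limiting density, nor a positive proportion in the ordering by action. Theorems \ref{thm:spec} and \ref{thm:cheb} use the contact form only through the existence of a Birkhoff section.
\end{remark}

\begin{remark}
The shadowing maps of Section \ref{sec:prelim} are due to Fathi \cite{Fathi}. The idea of enclosing a point by stable and unstable sets, in order to get uniform constants, comes from the work of Addas-Zanata and Jacoia on smooth maps isotopic to the identity \cite{AZ,AZJ}. For homeomorphisms isotopic to the identity, orbits are glued by the forcing theory of Le Calvez and Tal \cite{LT}; see also \cite{GT}. Section \ref{sec:semigroup} is a variant of the topological horseshoes of Kennedy and Yorke \cite{KY}.
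\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the facts on laminations that we need. Section \ref{sec:semigroup} constructs $\cM$, and Section \ref{sec:proof} completes the proof of Theorem \ref{thm:surface}. Section \ref{sec:reeb} proves the results on Reeb flows.

\section{Preliminaries}\label{sec:prelim}

\subsection{Laminations and trees}
We refer to \cite{CB,FLP} for this subsection. Give $F$ a complete hyperbolic metric of finite area, and let $D=\wF\cup\partial D$ be the closed disc. Every $g\in\Gamma$ extends to an orientation preserving homeomorphism of $D$. On $\partial D$ it agrees with the corresponding lift of $\varphi^{\deg g}$.

Let $\Lambda^s,\Lambda^u$ be the lifts of the stable and unstable measured geodesic laminations of $\varphi|_{F_0}$. We may assume that they lie over the interior of $F_0$. For a leaf $w$, we denote by $gw$ the leaf whose endpoints are the images of those of $w$. On points and other subsets of $D$, the group $\Gamma$ always acts by the lifts of the powers of $f$.

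Let $T^s,T^u$ be the metric completions of the real trees dual to $\Lambda^s,\Lambda^u$. Let
\[
q=(q^s,q^u):\wF\to T^s\times T^u
\]
be the collapsing map, with the sum metric on the product. It is continuous and equivariant under deck transformations. There is $\kappa>1$ such that each $g\in\Gamma$ acts on $T^s$ as a homothety of ratio $\kappa^{\deg g}$, and on $T^u$ as a homothety of ratio $\kappa^{-\deg g}$.

Choose a nonsingular periodic point of $\varphi$ in the interior of $F_0$, and a lift of it in $E$. Let $a\in\Gamma_0$ be an element of positive degree whose corresponding lift of $\varphi^{\deg a}$ fixes this point and its four half-leaves. Let $m\subset\Lambda^s$ and $\ell\subset\Lambda^u$ be the two corresponding leaves. We call the leaves $gm$ \emph{stable walls} and the leaves $g\ell$ \emph{unstable walls}. A \emph{side} of a wall is one of the two closed arcs of $\partial D$ bounded by its endpoints.

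We use the following standard facts. Here and below, each statement has a \emph{mirror} statement, obtained by exchanging $s$ with $u$ and $f$ with $f^{-1}$.

\begin{itemize}
\item[(L1)] Distinct walls have no common endpoint, and walls of the same kind do not cross. A stable wall is a point of $T^s$ whose complement has exactly two components. These \emph{half-trees} $\tau(I)$ correspond to its two sides $I$. Stable walls are dense in every nondegenerate segment of $T^s$, and they accumulate on the geodesic $m$ from both sides.
\item[(L2)] The set $q^s(\ell)$ is an $a$-invariant line through the point $m\in T^s$. On $\partial D$, the map $a$ has four fixed points. The ends of $\ell$ are attracting and the ends of $m$ are repelling.
\item[(L3)] The map $q$ has a constant value $p_N$ on each $N\in\cN$. There is $c_0>0$ with $d(p_N,p_{N'})\ge c_0$ for $N\ne N'$. A geodesic ray with bounded image under $q$ ends at a limit point of some $N\in\cN$.
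\item[(L4)] Any two of the $\Gamma_0$-translates of $\ell$ and $m$ are joined by a finite chain of such translates in which consecutive members cross.
\end{itemize}

Facts (L1) and (L2) hold because $m$ and $\ell$ are regular leaves of minimal laminations. For (L3), the sum of the two transverse measures on a component of $F_0$ is comparable to the singular flat metric, in which each boundary circle is collapsed to a point. For (L4), cover a path in $E$ avoiding the singularities by foliation boxes. Each box is crossed by translates of both $\ell$ and $m$.

\subsection{The shadowing maps}
\begin{lemma}\label{lem:shadow}
There is a continuous $\Gamma$-equivariant map $\Pi=(\Pi^s,\Pi^u):\wF\to T^s\times T^u$ at bounded distance from $q$. If a lifted neighborhood of a puncture lies in $N$, then $\Pi(x)\to p_N$ uniformly as $x$ goes into the puncture within that neighborhood.
\end{lemma}

\begin{proof}
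For $\deg g=\pm1$, the function $x\mapsto d(q(gx),gq(x))$ descends to a continuous function on $F$ which depends only on $\deg g$. It vanishes near the punctures, so it is bounded. Choose $g_n\in\Gamma$ of degree $n$ for each $n\in\mathbb Z$, and put
\[
\Pi^s(x)=\lim_{n\to+\infty}g_n^{-1}q^s(g_nx),\qquad \Pi^u(x)=\lim_{n\to-\infty}g_n^{-1}q^u(g_nx).
\]
The terms do not depend on the choice of $g_n$, and consecutive terms are at distance $O(\kappa^{-|n|})$. This gives uniform convergence, equivariance and the bound. For fixed $n$, the terms equal the coordinates of $p_N$ when $x$ is deep enough in the puncture. This gives the last assertion.
\end{proof}

\subsection{Four caps}
Let $p^s:T^s\to\mathbb R$ be the nearest point projection to the line $q^s(\ell)$, in the signed distance from $m$. By (L1) it vanishes only at $m$. Put $X^s=p^s\circ\Pi^s$, so that $X^s(ax)=\kappa^{\deg a}X^s(x)$. Number the sides of $m$ by $1$ and $2$, with $p^s>0$ on the half-tree of side $1$. Let $\xi_j$ be the end of $\ell$ on side $j$. Define $X^u$ and number the sides of $\ell$ in the mirror way.

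A \emph{cap} is a closed disc cut off from $D$ by a properly embedded arc. Interiors and closures are taken in $D$. The stable walls crossing $\ell$ cut off a basis of neighborhoods of $\xi_j$. Since $\Pi^s$ is at bounded distance from $q^s$, the closures of the sets $\{X^s>r\}$ form a basis of neighborhoods of $\xi_1$. The same holds for $\{X^s<-r\}$ and $\xi_2$.

Choose four disjoint small caps. The cap $U_j$ is a neighborhood of $\xi_j$, and the cap $V_i$ is a neighborhood of the end of $m$ on side $i$ of $\ell$. We require $X^s\ge1$ on $U_1\cap\wF$ and $X^s\le-1$ on $U_2\cap \wF$, and the mirror conditions for $V_1,V_2$. Put
\[
U=U_1\cup U_2,\quad V=V_1\cup V_2,\quad Y=U\cup(\partial D\setminus\Int V),\quad Y'=V\cup(\partial D\setminus\Int U).
\]
The set $Y$ has two components $Y_j\ni\xi_j$, and each meets both $V_1$ and $V_2$. By (L2) and the previous paragraph, $a^nY_j$ shrinks to $\xi_j$ as $n\to+\infty$. Replacing $a$ by a power, we assume
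\[
aY\subset\Int U,\qquad a^{-1}Y'\subset\Int V.
\]
Thus the sets $a^nY$ decrease and the sets $a^{-n}U$ increase. For every $t>0$ and all large $n$,
\begin{equation}\label{eq:absorb}
\overline{\{X^s>t\}}\subset a^{-n}\Int U_1,\qquad \overline{\{X^s<-t\}}\subset a^{-n}\Int U_2 .
\end{equation}
Also, each interior point of side $j$ of $m$ lies in $a^{-n}\Int U_j$ for large $n$, and $a^{-n}U_j\cap\partial D$ is contained in side $j$.

\section{A semigroup of maps with fixed points}\label{sec:semigroup}

\begin{defn}
Let $\cM$ be the set of $g\in\Gamma$ of positive degree such that
\[
gY\subset\Int U,\qquad g^{-1}V\subset\Int V,\qquad gV_i\cap U_j\ne\emptyset\quad\text{for all } i,j\in\{1,2\}.
\]
\end{defn}

We have $a\in\cM$, because $aY_j\subset U_j$ and $Y_j$ meets both $V_i$. We will use the following observation.

\smallskip
\noindent$(*)$ \emph{A continuum which avoids $V$ and meets $U_1$ and $U_2$ intersects every continuum which avoids $U$ and meets $V_1$ and $V_2$.}
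\smallskip

Otherwise, adding $U$ to the first and $V$ to the second would give disjoint continua in $D$ containing linked pairs of boundary points.

\begin{proposition}\label{prop:fixed}
The set $\cM$ is a semigroup, and each of its elements has a fixed point in $\wF$.
\end{proposition}

\begin{proof}
Let $g,g'\in\cM$. The two inclusions clearly hold for $g'g$. Each of $V_1,V_2$ lies in the interior of one of the disjoint caps $gV_1,gV_2$. So $gV_i\setminus V$ is a cap with at most two disjoint subcaps removed, and is path connected. It meets $U_1$ and $U_2$, so it contains a path between them. In the same way, $g'^{-1}U_j\setminus U$ contains a path from $V_1$ to $V_2$. By $(*)$ the two paths meet. Hence $g'gV_i\cap U_j\neq\emptyset$ and $g'g\in\cM$.

Now let $g\in\cM$ and $n\geq1$. The continuum $A_n=D\setminus g^n\Int V$ avoids $V$. Since $g^n\in\cM$, the connected set $U_j$ meets both $g^nV_1$ and $g^nV_2$, so it meets $A_n$. Likewise $A_n'=D\setminus g^{-n}\Int U$ is a continuum which avoids $U$ and meets both $V_i$. By $(*)$, the decreasing compact sets $A_n\cap A'_n$ are nonempty.

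Their intersection is the set of points whose full $g$-orbit avoids $U\cup V$, since $gU\subset\Int U$ and $g^{-1}V\subset\Int V$. It misses $\partial D$, because $g(\partial D\setminus V)\subset U$. So the orientation preserving homeomorphism $g$ of the plane $\wF$ has a nonempty compact invariant set. By Brouwer's plane translation theorem it has a fixed point.
\end{proof}

The next lemma is our test for membership in $\cM$. Case (A) is a crossing already present for $\varphi$. In case (B), one of the four intersections is invisible at infinity and is supplied by an orbit of $f$.

\begin{lemma}\label{lem:test}
Let $g\in\Gamma$ and $n\geq 0$ satisfy $\deg(a^nga^n)>0$ and
\begin{equation}\label{eq:trap}
g\,a^nY\subset a^{-n}\Int U,\qquad g^{-1}a^{-n}Y'\subset a^n\Int V.
\end{equation}
Then $a^nga^n\in\cM$ in each of the following cases.
\begin{itemize}
\item[(A)] The wall $g\ell$ crosses $m$.
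\item[(B)] For some $i,j$, side $i$ of $\ell$ is mapped by $g$ to an arc disjoint from side $j$ of $m$, and $g\,a^nV_i$ meets $a^{-n}U_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\hat g=a^nga^n$. The two inclusions in the definition of $\cM$ follow from \eqref{eq:trap}. Suppose that the end $g\xi_k$ of $g\ell$ lies on side $j'$ of $m$. The connected set $ga^nY_k$ contains this end, so it lies in $a^{-n}U_{j'}$. Since $Y_k$ meets $V_1$ and $V_2$, the cap $U_{j'}$ meets both $\hat gV_1$ and $\hat gV_2$. In the mirror way, if an end of $g^{-1}m$ lies on side $i'$ of $\ell$, then $\hat gV_{i'}$ meets both $U_1$ and $U_2$.

In case (A), both values of $j'$ occur. In case (B), the values $j'\neq j$ and $i'\ne i$ occur. This gives every intersection except $\hat gV_i\cap U_j$, which is nonempty by assumption.
\end{proof}

\begin{corollary}\label{cor:generate}
The group $\langle\cM\rangle$ contains $\Gamma_0$.
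\end{corollary}

\begin{proof}
Suppose that $g\ell$ crosses $m$. The sets $ga^nY_j$ shrink to points of $\partial D$ which are not ends of $m$, and the mirror statement holds. So \eqref{eq:trap} holds for large $n$. By Lemma \ref{lem:test} we get $a^nga^n\in\cM$, and so $g\in\langle\cM\rangle$.

It follows that if $g\ell$ crosses $g'm$, then $g'^{-1}g\in\langle\cM\rangle$. Given $g\in\Gamma_0$, apply this along a chain from $m$ to $g\ell$ provided by (L4).
\end{proof}

\section{Proof of Theorem \ref{thm:surface}}\label{sec:proof}

Properties (i) and (ii) have been proved. For (iii) we need three lemmas. The first one encloses a point in a cage of walls.

\begin{lemma}\label{lem:cage}
Let $x\in\wF$ satisfy $\Pi(x)\neq p_N$ for all $N\in\cN$. There are a compact neighborhood $O$ of $x$, a number $\delta>0$, and finite nonempty families of sides $I_j$ of stable walls and $J_k$ of unstable walls, such that
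\[
\bigcap_jI_j\cap\bigcap_kJ_k=\emptyset,
\]
each $\tau(I_j)$ contains the $\delta$-neighborhood of $\Pi^s(O)$, and each $\tau(J_k)$ contains the $\delta$-neighborhood of $\Pi^u(O)$.
\end{lemma}

\begin{proof}
By compactness of $\partial D$ and continuity of $\Pi$, it suffices to find, for each $\xi\in\partial D$, a side which misses $\xi$ and whose half-tree contains the relevant coordinate of $\Pi(x)$. Further sides can be added to make both families nonempty.

Take a geodesic ray ending at $\xi$. If its image in one of the trees is unbounded, a wall crossing the ray far enough out has such a side. Otherwise, by (L3), $\xi$ is a limit point of some $N$. Since $\Pi(x)\neq p_N$, we may assume $\Pi^s(x)\ne q^s(N)$. Take distinct stable walls $w,w'$, in this order, in the interior of the segment from $\Pi^s(x)$ to $q^s(N)$. The point $\xi$ lies on the far side of $w'$, which is disjoint from the near side of $w$.
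\end{proof}

We call such a set $O$, together with its sides, a \emph{cage}.

\begin{lemma}\label{lem:pair}
Let $(O,I_j,J_k)$ and $(O',I'_j,J'_k)$ be cages. Let $\ell_k$ be the wall of $J_k$ and $m'_j$ the wall of $I'_j$. If $\deg g$ is large enough and $gO\cap O'\neq\emptyset$, then for some $k,j$, either $g\ell_k$ crosses $m_j'$ or $gJ_k\cap I'_j=\emptyset$.
\end{lemma}

\begin{proof}
Suppose not, and take $x\in O$ with $gx\in O'$. Consider the family of all the arcs $gJ_k$ and $I'_j$. No two of their walls cross. Any two of the arcs meet: for arcs of different kinds this is our assumption, and for arcs of the same kind their half-trees have a common point. So any two arcs are nested or cover the circle. Hence the endpoints of an arc which is minimal for inclusion belong to all arcs of the family.

Suppose that this minimal arc is $gJ_k$. Then the ends of $g\ell_k$ lie in every $I'_j$. In $T^u$ we have
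\[
d(g\ell_k,\Pi^u(gx))=\kappa^{-\deg g}\,d(\ell_k,\Pi^u(x)).
\]
For large $\deg g$, uniformly in $x\in O$, this is smaller than the constant $\delta$ of $O'$. So $g\ell_k$ lies in every $\tau(J'_l)$, and its ends lie in every $J'_l$. This contradicts the definition of the cage $O'$.

If the minimal arc is $I_j'$, the mirror argument shows that the ends of $g^{-1}m'_j$ lie in all sides of the cage $O$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:trap}
Let $O,O'\subset\wF$ be compact. There is $n_0$ such that \eqref{eq:trap} holds whenever $n\ge n_0$, $\deg g\ge n_0$ and $gO\cap O'\neq\emptyset$.
\end{lemma}

\begin{proof}
We prove the first inclusion, the second being its mirror. Take $x\in O$ with $gx\in O'$. As in the previous proof, for $\deg g\ge0$ the wall $g\ell$ lies in a bounded set $Z\subset T^u$ depending only on $O$ and $O'$.

\emph{We claim that there is $t>0$ such that a stable wall $w$ which crosses a wall in $Z$ and satisfies $|p^s(w)|\le t$ has $d(w,m)\le1$.} Choose unstable walls $\ell^-,\ell^+$ crossing $m$, so far from $\ell$ on its two sides that $Z$ lies between them. Choose stable walls $m^-,m^+$ on the two sides of $m$, so close to $m$ that they cross $\ell^-,\ell,\ell^+$ and $d(m^\pm,m)\le1$. Let $0<t<\min d(m^\pm,m)$.

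A wall $w$ as in the claim lies between $m^-$ and $m^+$. Its crossing point with the wall in $Z$ therefore lies in the compact quadrilateral bounded by $m^\pm$ and $\ell^\pm$. Since $w$ cannot cross $m^\pm$, it leaves this quadrilateral through $\ell^-$ and $\ell^+$. So it separates $m^-$ from $m^+$ and lies on the segment $[m^-,m^+]\subset T^s$. This proves the claim.

For $j=1,2$, choose a stable wall $w_j$ crossing $\ell$ so close to $\xi_j$ that the half-tree $\tau_j$ on the side of $\xi_j$ is at distance at least $1$ from $\Pi^s(O)$. The closure of $(\Pi^s)^{-1}(\tau_j)$ is a neighborhood of $\xi_j$. So it contains $a^nY_j$ for large $n$.

The half-tree $g\tau_j$ is at distance at least $\kappa^{\deg g}$ from $\Pi^s(gx)\in\Pi^s(O')$. So, for large $\deg g$, it is at distance more than $1$ from $m$. The wall $gw_j$ crosses $g\ell\in Z$, so the claim gives $|p^s(gw_j)|>t$. The geodesic from $m$ to any point of $g\tau_j$ passes through $gw_j$. Hence $|p^s|>t$ on all of $g\tau_j$. By equivariance of $\Pi^s$,
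\[
g\,a^nY_j\subset\overline{\{|X^s|>t\}}.
\]
Since $t$ does not depend on $g$, the lemma follows from \eqref{eq:absorb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Put $\varepsilon=c_0/(2\kappa)$ and $O_N=\{x\in\wF: d(\Pi(x),p_N)<\varepsilon\}$. These open sets are disjoint and are permuted by the deck transformations. Let $K$ be the projection to $F$ of the complement of their union. It is compact by Lemma \ref{lem:shadow}. Define $N(x)=N$ for $x\in O_N$.

If $\deg g=1$, $x\in O_N$ and $gx\in O_{N'}$, then $d(p_{gN},p_{N'})<\kappa\varepsilon+\varepsilon<c_0$. So $N'=gN$, and induction gives the first part of (iv). The second part follows from Lemma \ref{lem:shadow}, because the points $p_N$ are $c_0$-separated and $2\varepsilon<c_0$.

It remains to prove (iii). By Lemma \ref{lem:cage}, finitely many cages cover $\widetilde K$. Fix two of them, $O$ and $O'$. Let $g$ have large degree and satisfy $gO\cap O'\ne\emptyset$. Let $\ell_k$ and $m'_j$ be given by Lemma \ref{lem:pair}. Write $\ell_k=b\ell$ and $m'_j=b'm$, where $b,b'$ belong to a finite subset of $\Gamma$ fixed in advance. The element $g_0=b'^{-1}gb$ maps a point of $b^{-1}O$ into $b'^{-1}O'$.

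Say that $b^{-1}J_k$ is side $i_0$ of $\ell$ and that $b'^{-1}I'_j$ is side $j_0$ of $m$. On the compact set $b'^{-1}O'$, the function $X^s$ does not vanish and has the sign of side $j_0$. By \eqref{eq:absorb} and its mirror,
\[
b'^{-1}O'\subset a^{-n}U_{j_0},\qquad b^{-1}O\subset a^nV_{i_0}
\]
for all large $n$. Thus $g_0$ is in case (A) or case (B) of Lemma \ref{lem:test}. By Lemma \ref{lem:trap}, it satisfies \eqref{eq:trap} if $n$ and $\deg g$ are large. All thresholds depend only on the finitely many cages. So there is a single $n$ for which
\[
(a^nb'^{-1})\,g\,(ba^n)\in\cM
\]
whenever $\deg g$ is large.

Only finitely many $g$ of bounded nonnegative degree satisfy $g\widetilde K\cap\widetilde K\ne\emptyset$. For each of them take $k=g^{-1}$ and $k'=a$.
\end{proof}

\section{Applications in Reeb dynamics}\label{sec:reeb}

Until the last subsection, $M$ is closed and hyperbolic, and $\pi=\pi_1(M)$. Let $S$ be a Birkhoff section with boundary link $L$, interior $F$ and return map $f$. Then $M\setminus L$ is the mapping torus of $f$. Since $M$ is hyperbolic, $\chi(F)<0$. We refer to \cite{AFW} for three-manifold topology.

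Fix $o\in\wF$. For $g\in\Gamma$ of degree $n\ge0$ and any $x\in\wF$, form a loop in $M$ as follows. Project a path from $o$ to $x$, follow the flow for $n$ returns, and project a path from $gx$ to $o$. Its class $\theta(g)\in\pi$ does not depend on $x$. This extends to a surjection $\theta:\Gamma\to\pi$ with
\[
\theta(g'g)=\theta(g)\theta(g').
\]
A fixed point of $g$ gives a closed orbit with $n$ returns in the free homotopy class of $\theta(g)$.

Let $\Delta\subset\wF$ be the part in $\wF$ of a compact fundamental domain in the universal cover of $S$. Points of $\Delta$ are joined to $o$ by paths of bounded length in $M$. The \emph{class} of an orbit segment from $F$ to $F$ with $n$ returns is $\theta(g)$, where $\deg g=n$, $x\in\Delta$ lifts its initial point, and $gx\in\Delta$. There are boundedly many choices for it.

\subsection{The piece which carries the fundamental group}
\begin{lemma}\label{lem:piece}
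The normal form of $f$ has a cycle $F_0$ of pseudo-Anosov components such that $\theta(\Gamma_0)=\pi$, and such that the stabilizer of each $N\in\cN$ has cyclic image $Z_N\subset\pi$.
\end{lemma}

\begin{proof}
The normal form cuts $M$ along tori into pieces. They are the solid tori around $L$ and the mapping tori of the cycles of annuli, of periodic components and of pseudo-Anosov components. All but the last kind are Seifert fibered.

The group $\pi$ acts without inversion on the tree dual to the preimage of the tori in $\mathbb H^3$. Edge stabilizers are abelian, hence cyclic, and have $H_2=0$. Since $H_3(\pi)\ne0$, the Mayer--Vietoris sequence gives a vertex stabilizer with $H_3\neq0$. It has finite index, since a subgroup of infinite index is the group of an open aspherical three-manifold. So $\pi$ has a finite orbit in the tree, and therefore fixes a vertex.

Let $W$ be the corresponding piece. Then $\pi_1(W)\to\pi$ is onto, and the preimage $\widetilde W\subset\mathbb H^3$ is connected. Each component of $\mathbb H^3\setminus\widetilde W$ is attached to $\widetilde W$ along a single boundary component, so its stabilizer is cyclic. Thus every component of $M\setminus W$ has cyclic image in $\pi$.

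It remains to show that $W$ is not Seifert fibered. By van Kampen's theorem in $\mathbb H^3$, the group $\pi_1(\widetilde W)$ is normally generated by the groups of its boundary components. So $\pi$ is the quotient of $\pi_1(W)$ by the normal closure of some subgroups of the boundary tori. If $W$ were Seifert fibered, the fiber would generate a cyclic normal subgroup, which must be trivial in $\pi$. Then $\pi$ would be the group of the base orbifold with some powers of boundary loops killed. This is again the group of a two-dimensional orbifold, which is impossible.
\end{proof}

Apply Theorem \ref{thm:surface} to this $F_0$. By (ii), the semigroup $\Sigma=\theta(\cM)$ generates $\pi$. Let $\widetilde K$ be the compact set of points of $\Delta$ lying over $K$.

By (iv), the map $N$ takes finitely many values on $\Delta$. The elements sending one given value to another form a coset of a stabilizer. So there is a finite set $\Psi\subset\pi$ such that a segment starting at $x\in\Delta$ and avoiding $K$ has its class in
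\begin{equation}\label{eq:island}
Z_{N(x)}\Psi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Represent $\sigma_i$ by $g_i\in\Gamma$ of degree $n_i$ with $g_i\widetilde K\cap\widetilde K\neq\emptyset$. By (iii), $\hat g_i=k_i'g_ik_i\in\cM$ for some $k_i,k_i'\in\Phi$. The product $\hat g_r\cdots\hat g_1$ lies in $\cM$, so it has a fixed point. The resulting closed orbit makes at most $\sum n_i+Cr$ returns, and its class is
\[
\prod_{i=1}^r\theta(k_i)\theta(g_i)\theta(k_i').
\]
Since $\Phi$ is finite, this proves (1).

For (2), apply \eqref{eq:island} to all initial subsegments, and use that the return time is bounded. The lifted segment stays within a bounded distance of an orbit of one of finitely many cyclic groups, up to translation. So it stays near a point or near an axis. The finitely many orbits in $L$ satisfy the same conclusion, after adding their closed geodesics to the list.
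\end{proof}

\subsection{Counting closed orbits}
\begin{proof}[Proof of Theorem \ref{thm:cheb}]
The letters $c,C$ denote positive constants independent of $n$, and $\tilde o\in\mathbb H^3$ is the base point. We use three families of sets.
\begin{itemize}
\item[-] $\cB(n)\subset\pi$ is the set of classes of orbit segments with at most $n$ returns, and $b(n)=\sharp\cB(n)$.
\item[-] $\Sigma(n)=\{\theta(g):g\in\cM,\ \deg g\le n\}$, and $s(n)=\sharp\Sigma(n)$.
\item[-] $\cQ(n)$ is the set of conjugacy classes sent into $\Omega$ which contain a closed orbit, simple or not, with at most $n$ returns.
\end{itemize}
The return time is bounded, so the elements of $\cB(n)$ move $\tilde o$ by at most $C(n+1)$, and $b(n)$ is finite. We have $\sharp\cQ(n)\le b(n)$ and $b(n+n')\le b(n)b(n')$. Hence $h=\lim\frac1n\log b(n)$ exists, and $b(n)\ge e^{hn}$.

\smallskip\noindent\emph{Step 1. There is $C_1$ such that}
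\begin{equation}\label{eq:s1}
s(n)\le C(n+1)\bigl(\sharp\cQ(n+C_1)+1\bigr).
\end{equation}
A closed subsemigroup of a compact group is a subgroup, so $\rho(\Sigma)$ is dense in $G$. Choose a nonempty open set $\Omega'$ and a neighborhood $\mathcal W$ of $1$ with $\Omega'\mathcal W\subset\Omega$. By compactness there is a finite set $\mathcal U\subset\Sigma$ such that each $\gamma\in\pi$ has $\rho(\gamma u)\in\Omega'$ for some $u\in\mathcal U$.

We now use a standard ping-pong argument; compare \cite{AMS}. The semigroup $\Sigma$ contains two elements which do not commute. Together with their product, they give three elements whose axes have six distinct endpoints. Let $v_1,v_2,v_3$ be high powers of these elements with $\rho(v_i)\in\mathcal W$.

Let $\gamma\ne1$. Seen from $\tilde o$, the direction of $\gamma\tilde o$ is close to the repelling point of at most one $v_i$. The direction of $\gamma^{-1}\tilde o$ is close to the attracting point of at most one $v_i$. For a remaining index $i$, the broken geodesic through
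\[
\dots,\ \tilde o,\ \gamma\tilde o,\ \gamma v_i\tilde o,\ \gamma v_i\gamma\tilde o,\ \dots
\]
has angles bounded away from zero. For all but finitely many $\gamma$ its segments are long, so it is a uniform quasigeodesic. Then the axis of $\gamma v_i$ passes within distance $C$ of $\tilde o$.

So all but boundedly many $\gamma\in\Sigma(n)$ give an element $\gamma uv_i\in\Sigma(n+C_1)$ which is sent into $\Omega$ and has its axis within distance $C$ of $\tilde o$. This assignment is boundedly many to one. By (i), the conjugacy class of $\gamma uv_i$ belongs to $\cQ(n+C_1)$. Its translation length is therefore at most $C(n+1)$, so it contains at most $C(n+1)$ elements with axis that close to $\tilde o$. This proves \eqref{eq:s1}. In particular $s(n)$ is finite.

\smallskip\noindent\emph{Step 2. For $0\le j\le n$,}
\begin{equation}\label{eq:s2}
s(n-j)\le Ce^{-cj}s(n).
\end{equation}
Choose $j_0$ so that $\Sigma(j_0)$ generates $\pi$. Since $\pi$ is not amenable, there is $\eta>0$ with $\sharp(A\cup A\Sigma(j_0))\ge(1+\eta)\sharp A$ for all finite $A\subset\pi$. Taking $A=\Sigma(n)$ gives $s(n+j_0)\ge(1+\eta)s(n)$, and \eqref{eq:s2} follows. So $s(n)$ grows exponentially, and \eqref{eq:s1} gives $h>0$.

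\smallskip\noindent\emph{Step 3. For large $n$,}
\begin{equation}\label{eq:s3}
b(n)\le C\,s(n-C_1).
\end{equation}
By (iii), segments with endpoints in $K$ and at most $n$ returns have at most $Cs(n+C)$ classes. By \eqref{eq:island}, segments with at most $j$ returns which avoid $K$, except possibly at an endpoint, have at most $C(j+1)$ classes. Cutting a segment at its first and last visits to $K$, we get
\[
b(n)\le C(n+1)+C\sum_{i+j\le n}(i+1)(j+1)\,s(n-i-j+C).
\]
By \eqref{eq:s2}, this gives $b(n)\le Cs(n+C_2)$ for large $n$ and some constant $C_2$. Now use $b(n)\le b(C_1+C_2)\,b(n-C_1-C_2)$.

\smallskip\noindent\emph{Step 4. For large $n$ we have $\sharp\cP_\Omega(n)\ge c\,b(n)/n$.}
By \eqref{eq:s1} and \eqref{eq:s3},
\[
\sharp\cQ(n)\ge c\,s(n-C_1)/n\ge c\,b(n)/n .
\]
Multiply covered orbits with at most $n$ returns account for at most $n\,b(\lfloor n/2\rfloor)$ classes. By \eqref{eq:s2} and \eqref{eq:s3}, this is at most $Cne^{-cn}s(n-C_1)$, which is $o(\sharp\cQ(n))$. The remaining classes of $\cQ(n)$ lie in $\cP_\Omega(n)$.

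\smallskip\noindent\emph{Step 5. For large $n$ we have $\sharp\cP(n)\le C\,b(n)/n$.}
Fix $0<\epsilon<h/2$. There are $O(e^{2\epsilon n})$ primitive closed geodesics of length at most $\epsilon n$. So at most $Cne^{2\epsilon n}$ classes of $\cP(n)$ are trivial or are multiples of these geodesics. This is $o(b(n)/n)$.

Take any other class, and lift a corresponding closed orbit to a curve in $\mathbb H^3$ invariant under an element $\gamma$ of the class. Its successive returns lie within a bounded distance of points $w_j\tilde o$, where $w_{j+1}\in w_j\cB(1)$ and $w_j^{-1}\gamma w_j\in\cB(n)$. The projections of these points are $C$-dense in the axis of $\gamma$. So the $w_j$ lie in at least $\epsilon n/C$ different cosets $Z w_j$ of the centralizer $Z$ of $\gamma$. The class therefore has at least $\epsilon n/C$ elements in $\cB(n)$. This proves Step 5.

\smallskip
Steps 4 and 5, together with $b(n)\ge e^{hn}$, give all the assertions of the theorem.
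\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
The quotient manifold is hyperbolic by geometrization. Apply Theorem \ref{thm:cheb} to it, with $\rho$ defining the covering and $\Omega$ the conjugacy class of $g$. A simple closed orbit in this class has a lift whose stabilizer is $\langle g\rangle$. The period of the lift is at most a constant times the number of returns.
\end{proof}

\subsection{Manifolds which are not hyperbolic}
\begin{lemma}\label{lem:glue}
Let $T$ be an embedded torus in a closed oriented three-manifold $M$. There is a Reeb flow on $M$ preserving each torus $T\times\{t\}$ of a collar $T\times[0,1]$. If a component of the complement of the collar is Seifert fibered with oriented fibers, the orbits in that component can be taken to be the fibers.
\end{lemma}

\begin{proof}
Each complementary component has a positive contact form equal to $u(t)\,dx+v(t)\,dy$ near each boundary torus. To see this, fill its boundary with solid tori, take a positive contact structure, and make the cores transverse. Then choose a contact form equal to $dz+r^2d\vartheta$ near the cores, and drill them out; see \cite{Geiges}.

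In the Seifert case, choose the fillings so that the cores are regular fibers and the Euler number is nonzero with the appropriate sign. Then use a Boothby--Wang form \cite{KL}, which has the same normal form near regular fibers.

The contact condition for $u\,dx+v\,dy$ says that the plane curve $(u,v)$ turns around the origin in a fixed direction. Any two germs of such curves can be joined by such a curve. This extends the form over the collar, with Reeb field tangent to the tori.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
One direction is contained in Theorem \ref{thm:cheb}. Suppose that $M$ is not hyperbolic. By geometrization, one of the following cases occurs.

\begin{itemize}
\item[i)] \emph{$M$ is reducible, or is irreducible and contains an incompressible torus.} Let $T$ be an essential sphere with a small trivial handle added in the first case, and that torus in the second. We claim that some lift $T'$ of $T$ to a finite regular cover $M'$ is non-separating.

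If $T$ separates, then $\pi_1(M)=A*_HA'$, where $H$ is trivial or $\mathbb Z^2$ and is proper in both factors. The subgroup $H$ is separable, by residual finiteness or by \cite{LN}. So in some finite quotient its image is proper in the images of both $A$ and $A'$. In the corresponding cover, every vertex of the graph dual to the lifts of $T$ has valence at least two. This graph contains a cycle, which proves the claim.

Take a Reeb flow preserving $T$. Closed orbits in $M'$ have zero intersection number with $T'$. Let $G$ be the quotient of $\pi_1(M)$ by the kernel of $\pi_1(M')\to H_1(M';\mathbb Z/2)$. Let $g\in H_1(M';\mathbb Z/2)\subset G$ have odd intersection with $T'$. A closed orbit in the conjugacy class of $g$ would lift to a closed orbit of $M'$ with class $g$. So there is none.

\item[ii)] \emph{$M$ is Seifert fibered over a sphere with three cone points.} Let $T$ bound a neighborhood of a regular fiber, and apply Lemma \ref{lem:glue}. All simple closed orbits except the three singular fibers are trivial in the triangle group of the base. This group has a nontrivial finite quotient.

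\item[iii)] \emph{$M$ is $S^3$ or a lens space.} A quotient of an irrational ellipsoid has only two simple closed orbits.\qedhere
\end{itemize}
\end{proof}

\end{document}
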